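\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eqdef}{\overset{\mbox{\tiny{def}}}{=}}
\newcommand{\cs}{c_s}
\newcommand{\R}{\mathcal{R}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\jet}{\mathbf{j}}
\newcommand{\ug}{\underline{g}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Riem}{\mathrm{Riem}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

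\begin{document}

\title[Cosmic no-hair for the Euler-Einstein system with shocks]{Global Existence and Cosmic No-Hair for Large $\mathbb{T}^2$-Symmetric Solutions with Shocks to the Euler-Einstein System with a Positive Cosmological Constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Euler-Einstein system with a positive cosmological constant and the equation of state $p=\cs^2\rho$, $0<\cs<1$, far from the Friedmann-Lema\^{\i}tre-Robertson-Walker family. We consider $\mathbb{T}^2$-symmetric data on $\mathbb{T}^3$ of any size, in which the fluid has bounded variation and moves orthogonally to the symmetry orbits. We construct a future-global entropy solution whose metric is $C^{1,1}$ and whose fluid may contain shocks of any strength. We prove that every such solution is future causally geodesically complete and has the cosmic no-hair property: its curvature converges uniformly, at an exponential rate, to that of de Sitter space. When $\cs^2<1/3$, we also show that the fluid comes to rest in the mean and that its rescaled density converges. This gives a large-data counterpart, within the symmetry class, of the future-stability theorems of Rodnianski and Speck. The analysis is based on two maximum principles, one for the gravitational field and one for the fluid, that remain valid across shocks.
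\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The simplest model of a fluid-filled universe in accelerated expansion is the Euler-Einstein system with a cosmological constant $\Lambda>0$:
\begin{equation}\label{E:EE}
\Ric_{\mu\nu}-\tfrac12Rg_{\mu\nu}+\Lambda g_{\mu\nu}=T_{\mu\nu},\qquad D_\alpha T^{\alpha\mu}=0,\qquad T_{\mu\nu}=(\rho+p)u_\mu u_\nu+pg_{\mu\nu}.
\end{equation}
Here $g$ is a Lorentzian metric in $1+3$ dimensions, $D$ is its connection, $\rho>0$ is the proper energy density, and $u$ is the future-directed unit four-velocity. We take the pressure to be $p=\cs^2\rho$, with a constant speed of sound $0<\cs<1$.

Speck \cite{S}, extending his work with Rodnianski \cite{RoS} on irrotational fluids, proved that the Friedmann-Lema\^{\i}tre-Robertson-Walker (FLRW) solutions of \eqref{E:EE} on $\mathbb{T}^3$ are future-stable when $\cs^2<1/3$. Their small perturbations remain smooth and are future causally geodesically complete. Moreover, the fluid comes to rest, and the density converges after it is rescaled. The \emph{cosmic no-hair conjecture} predicts that the geometric part of this picture has nothing to do with smallness: a generic universe with $\Lambda>0$ that expands forever should look like de Sitter space to late-time observers.

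For a fluid, the conjecture meets an obstacle before the question of asymptotics arises. Expansion suppresses shocks in small solutions, but it cannot be expected to do so in large ones (compare \cite{RSt}). One must therefore continue the spacetime as a weak solution, subject to the second law of thermodynamics
\begin{equation}\label{E:entropy}
D_\alpha\big(\rho^{1/(1+\cs^2)}u^\alpha\big)\geq 0,
\end{equation}
and control it for an infinite time while shocks form, collide, and act on the metric. There is no general theory of large entropy solutions in several space dimensions, even in flat space. We therefore assume $\mathbb{T}^2$ symmetry. This class is inhomogeneous, it contains both polarizations of gravitational waves, and it includes the Gowdy class as the case of vanishing twist. Our results are summarized below; the precise statements are Theorems \ref{T:existence}, \ref{T:complete}, \ref{T:nohair}, and \ref{T:fluid}.

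\begin{quote}
\textbf{Main Results.} Let $\Lambda>0$ and $0<\cs<1$. Consider $\mathbb{T}^2$-symmetric initial data for \eqref{E:EE} on $\mathbb{T}^3$, with $C^{1,1}$ metric, such that the fluid moves orthogonally to the symmetry orbits and such that $\ln\rho$ and the rapidity of the fluid have bounded variation. \textbf{No smallness is assumed.} Choose the time orientation in which the orbits expand, and let $e^{2\tau}$ be proportional to their area. Then the data launch an entropy solution, with $C^{1,1}$ metric, that exists until $\tau=\infty$. Every such solution has the following properties.
\begin{enumerate}
\item It is future causally geodesically complete.
\item Its curvature tensor converges to that of de Sitter space, uniformly and at the rate $e^{-\tau}$. In the causal past of any observer, the metric converges to the de Sitter metric at the same rate.
\item Its energy-momentum tensor is $O(e^{-\mu\tau})$ for an explicit $\mu>3$. If $\cs^2\leq1/3$, then $\mu$ is the FLRW rate $3(1+\cs^2)$.
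\item If $\cs^2<1/3$, then $e^{3(1+\cs^2)\tau}\rho$ converges in $L^2$ to a limit that vanishes identically on no open set, and the correspondingly rescaled kinetic energy converges to $0$ in $L^2$.
\end{enumerate}
\end{quote}

\begin{remark}
The formulation of the no-hair conjecture in \cite{AR} asks for the convergence of all derivatives of the first and second fundamental forms. The curvature is discontinuous at a shock, so that formulation does not apply here. We prove uniform convergence of the metric, the second fundamental form, and the curvature.
\end{remark}

\begin{remark}
We do not treat vacuum regions or velocities with a component along the orbits. We also do not prove that the entropy solution is unique, although it agrees with the classical solution for as long as the latter exists (Remark \ref{R:weakstrong}). Properties (1)--(4) hold for every future-global entropy solution in our regularity class, however it was constructed.
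\end{remark}

\subsection{Comparison with previous work}

The small-data theory goes back to Friedrich \cite{F} and Ringstr\"om \cite{Rin}. The results of \cite{RoS,S} were extended to radiation in \cite{LVK} and to dust in \cite{HS}; see also \cite{O16}. For $\cs^2>1/3$, Rendall \cite{Ren} predicted an instability of the FLRW fluid, which is studied in \cite{O24,Mar}, and the stability of certain tilted homogeneous solutions was proved in \cite{FMO1,FMO2}. These works concern solutions without shocks.

For large data, Wald \cite{W} proved the no-hair property for homogeneous spacetimes that do not recollapse. Andr\'easson and Ringstr\"om \cite{AR} proved it for the Einstein-Vlasov system in Gowdy symmetry. In $\mathbb{T}^2$ symmetry they obtained it under an additional hypothesis called $\lambda$-asymptotics (see also \cite{Rad}). They name the Euler-Einstein system as a further case of interest, and they point to shocks as the possible difficulty. Creminelli, Hershkovits, Senatore, and Vasy \cite{CHSV} used mean curvature flow to prove a no-hair theorem for a given smooth spacetime with two-dimensional symmetry orbits. Plane-symmetric results are available for dust \cite{T} and for stiff fluids \cite{LT}, neither of which has genuinely nonlinear sound waves.

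The large-data theory of shocks for $p=\cs^2\rho$ in Minkowski space is due to Smoller and Temple \cite{ST}, following Nishida \cite{N}. Gowdy-symmetric solutions of the coupled system with $\Lambda=0$ were constructed locally in \cite{BLSS}. Global areal foliations were obtained by LeFloch and Rendall \cite{LR} and by Grubic and LeFloch \cite{GL}. More recently, Le Floch and LeFloch \cite{LL1,LL2} have developed a finite-energy theory in $\mathbb{T}^2$ symmetry. These works admit rougher metrics than we do. To our knowledge, geodesic completeness and de Sitter asymptotics have not previously been proved for a class of large inhomogeneous Euler-Einstein solutions with shocks.

\subsection{Comments on the analysis}

Let $H=\sqrt{\Lambda/3}$ and $h=-g(D\tau,D\tau)$. In de Sitter space, $h=H^2$. The twist enters the equations as a potential $V\geq0$ that is added to $\Lambda$. Strong gravitational waves can make $V$ grow, a large $V$ makes $h$ large, and a large $h$ weakens the damping of the waves. We break this cycle with a maximum principle for the quantity
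\[
\E=\max(h,H^2)\,\max(|Z_+|,|Z_-|,6)^2+24V,
\]
where $Z_\pm$ are shifted, normalized null derivatives of the wave amplitudes. This refines the light cone argument of \cite{Mon,BCIM}. The fluid contributes only terms of favorable sign, so the argument requires no bound on it. One consequence is $\limsup h\leq H^2$, which is the condition of $\lambda$-asymptotics from \cite{AR}.

We next bound the larger of the two Riemann invariants of the fluid, measured in the frame determined by $D\tau$. Riemann invariants were used for sup-norm bounds in the areal gauge in \cite{GL}. The self-gravitation of the fluid again has a favorable sign, and the expansion produces the decay rate $\mu$. To carry the estimate across shocks, we use explicit entropy currents of the exponential type introduced by Lax \cite{Lax}, and we let their exponent tend to infinity.

To construct solutions, we work in conformal coordinates. There the fluid satisfies the equations of special relativity with a gradient force, and the metric is $C^{1,1}$. The price is that future infinity becomes an unknown curve at finite coordinate time. We truncate the nonlinear terms at a level that depends on $\tau$, solve the truncated system by operator splitting (as in \cite{DH}) and the estimates of \cite{ST}, and then use the maximum principles to show that the truncation is never active.

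We do not obtain a bound on the total variation that is uniform in time. The convergence of the fluid is instead deduced from the dissipation of energy, a multiplier built from a primitive of the energy density (a device familiar from the compressible Navier-Stokes equations), and the inequality \eqref{E:entropy}.

\subsection{Outline of the structure of the paper}
\begin{itemize}
\item In Section \ref{S:notation}, we fix our notation.
\item In Section \ref{S:system}, we reduce the equations and define data and solutions.
\item In Section \ref{S:shocks}, we prove a maximum principle for fluids with shocks.
\item In Section \ref{S:apriori}, we derive the a priori estimates.
\item In Section \ref{S:global}, we prove global existence and geodesic completeness.
\item In Section \ref{S:asymptotics}, we determine the asymptotics of the metric and the fluid.
\item In Appendix \ref{A:glimm}, we record the form of the Smoller-Temple theorem that we use.
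\end{itemize}

\section{Notation}\label{S:notation}

\subsection{Coordinates and indices}
The quotient of spacetime by the symmetry group has coordinates $(t,x)\in[0,\infty)\times\mathbb{S}^1$. We identify functions on it with $x$-periodic functions on the half-plane. Indices $a,b$ refer to $(t,x)$, and indices $A,B,C,D\in\{1,2\}$ refer to the orbits. We set $\partial_\pm\eqdef\partial_t\pm\partial_x$. For the functions $\tau,\nu,P,Q,\R,\Psi,\m$ introduced below, a subscript $\pm$ denotes the derivative $\partial_\pm$. On other symbols it is a label. We write $y^+=\max(y,0)$ and $y^-=\max(-y,0)$.

\subsection{Domains}
For a point $q=(t_0,x_0)$ of the half-plane, $\Delta(q)$ is the closed triangle $\{0\leq t\leq t_0,\ |x-x_0|\leq t_0-t\}$. A \emph{trapezoid} is a set $\Delta(q)\cap\{t\leq t_1\}$, and $I_t$ denotes the interior of its section at time $t$. A \emph{past set} is a relatively open subset of $[0,\infty)\times\mathbb{S}^1$ that contains $\{t=0\}$ and contains $\Delta(q)$ whenever it contains $q$.

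\subsection{Constants}
We set
\begin{equation}\label{E:constants}
H\eqdef\sqrt{\frac\Lambda3},\qquad \kappa\eqdef\frac{1+\cs^2}{2\cs}>1,\qquad \mu\eqdef(1+\cs^2)\min\Big\{3,\frac{1+3\cs}{\cs(1+\cs)}\Big\}.
\end{equation}
Then $\mu=3(1+\cs^2)$ if $\cs^2\leq1/3$. In all cases $\mu>3$, because $3\cs^3-2\cs^2+1>0$. Unless we say otherwise, the positive constants $C$ and $c$ depend only on $\Lambda$, $\cs$, and the initial data.

\subsection{Differential inequalities}\label{SS:lipschitz}
Let $L$ be a nowhere vanishing Lipschitz vectorfield, let $f$ be Lipschitz, and let $F$ be continuous. If $Lf\leq F$ almost everywhere, then this inequality holds in integrated form along \emph{every} integral curve of $L$. Indeed, it holds along almost every curve because the flow is bi-Lipschitz, and it extends to the others by continuity. We use this fact without further comment.

\section{The Euler-Einstein System in \texorpdfstring{$\mathbb{T}^2$}{T2} Symmetry}\label{S:system}

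\subsection{The reduced equations}
We consider metrics of the form
\begin{equation}\label{E:metric}
g=e^{2\nu}(-dt^2+dx^2)+e^{2\tau+P}(\vartheta^1+Q\vartheta^2)^2+e^{2\tau-P}(\vartheta^2)^2,\qquad \vartheta^A=dy^A+\mathcal{A}^Adx.
\end{equation}
The coefficients depend only on $(t,x)$, and $y$ ranges over the quotient of $\mathbb{R}^2$ by a lattice. The area of an orbit is proportional to $\R\eqdef e^{2\tau}$. We identify vectors on the quotient with their lifts orthogonal to the orbits, and we assume that
\[
u=e^{-\nu}\hat u,\qquad \hat u\eqdef\cosh\phi\,\partial_t+\sinh\phi\,\partial_x,\qquad \hat n\eqdef\sinh\phi\,\partial_t+\cosh\phi\,\partial_x .
\]

Let $\hat g=e^{2\nu}(-dt^2+dx^2)$, with connection $\nabla$ and Gauss curvature $\mathscr{K}=e^{-2\nu}\partial_+\partial_-\nu$. Let $g_{AB}$ be the metric of the orbits, let $g^{AB}$ be its inverse, and let $f^A=e^{-2\nu}\partial_t\mathcal{A}^A$ and $f_A=g_{AB}f^B$. The standard Kaluza-Klein formulas read
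\begin{align*}
\Ric^A{}_B&=-\tfrac1{2\R}\nabla^a\big(\R\, g^{AC}\nabla_ag_{CB}\big)-\tfrac12f^Af_B,\\
\Ric_{ab}&=\big(\mathscr{K}+\tfrac12f^Af_A\big)\hat g_{ab}-\nabla_a\nabla_b\ln\R-\tfrac14g^{AB}g^{CD}\nabla_ag_{BC}\nabla_bg_{DA},
\end{align*}
and the mixed components $\Ric_{aA}$ vanish if and only if the $\R f_A$ are constant. These are the twist constants. After a rotation of the coordinates $y$, they equal $(0,\mathsf{K})$, which means that
\begin{equation}\label{E:twist}
\partial_t\mathcal{A}^2=\mathsf{K}e^{2\nu-4\tau+P},\qquad\partial_t\mathcal{A}^1=-Q\,\partial_t\mathcal{A}^2 .
\end{equation}
We define
\begin{gather*}
V\eqdef\tfrac14f^Af_A=\tfrac14\mathsf{K}^2e^{P-6\tau},\qquad\gamma_\pm\eqdef P_\pm+ie^PQ_\pm,\qquad\D_\pm\eqdef\partial_\pm+i\im\gamma_\pm,\\
\sigma\eqdef e^{2\tau+2\nu}\rho,\qquad\sT^{ab}\eqdef\sigma(\hat u^a\hat u^b+\cs^2\hat n^a\hat n^b),\qquad\Psi\eqdef2\cs^2\tau-(1-\cs^2)\nu .
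\end{gather*}
The $\gamma_\pm$ are the null derivatives, in an orthonormal frame, of the map $\gamma=(P,Q)$ into the hyperbolic plane with metric $dP^2+e^{2P}dQ^2$. The $\D_\pm$ are the corresponding covariant derivatives. Given \eqref{E:twist}, the system \eqref{E:EE} is equivalent to the evolution equations
\begin{subequations}\label{E:evolution}
\begin{align}
\partial_+\partial_-\tau&=-2\tau_+\tau_-+e^{2\nu}\Big(\Lambda+V+\frac{\rho-p}2\Big),\label{E:tau}\\
\partial_+\partial_-\nu&=\tau_+\tau_--\tfrac14\re(\gamma_+\bar\gamma_-)-e^{2\nu}\Big(3V+\frac{\rho+p}2\Big),\label{E:nu}\\
\D_\mp\gamma_\pm&=-\tau_+\gamma_--\tau_-\gamma_+-2e^{2\nu}V,\label{E:gamma}\\
\partial_a\sT^{a0}&=-\sigma\partial_t\Psi,\qquad\partial_a\sT^{a1}=\sigma\partial_x\Psi,\label{E:euler}
\end{align}
\end{subequations}
together with the constraints
\begin{equation}\label{E:constraint}
\mathcal{C}_\pm\eqdef\partial_\pm\tau_\pm+\tau_\pm^2-2\nu_\pm\tau_\pm+\tfrac14|\gamma_\pm|^2+\tfrac12(\rho+p)e^{2\nu\mp2\phi}=0.
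\end{equation}
The real and imaginary parts of \eqref{E:gamma} are wave equations for $P$ and $Q$. Thus \eqref{E:tau}--\eqref{E:gamma} have the form
\begin{equation}\label{E:F}
\partial_+\partial_-\m=\mathcal{F}(\jet,\sigma),\qquad\m\eqdef(\tau,\nu,P,Q),\qquad\jet\eqdef(\m,\m_+,\m_-),
\end{equation}
where $\mathcal{F}$ is smooth in $\jet$ and affine in $\sigma$. We will also use the following forms of \eqref{E:tau} and \eqref{E:euler}:
\begin{gather}
\tfrac12\partial_+\partial_-\R=S\eqdef\R e^{2\nu}(\Lambda+V)+\tfrac12(1-\cs^2)\sigma,\label{E:area}\\
(1+\cs^2)\partial_\mp(\sigma e^{\mp2\phi})+(1-\cs^2)\partial_\pm\sigma=-2\sigma\Psi_\pm.\label{E:eulernull}
\end{gather}
Finally, the entropy inequality \eqref{E:entropy} reads
\begin{equation}\label{E:entropyflat}
\partial_a\big((e^{\Psi}\sigma)^{1/(1+\cs^2)}\hat u^a\big)\geq0 .
\end{equation}

\subsection{Initial data}
At $t=0$, we interpret $\partial_\pm\tau_\pm$ in \eqref{E:constraint} as the right-hand side of \eqref{E:tau} plus $\pm2\partial_x\tau_\pm$. The equations $\mathcal{C}_\pm=0$ are then the sum and the difference of the Gauss and Codazzi constraints.

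\begin{definition}\label{D:data}
\emph{Admissible data} consist of a constant $\mathsf{K}$ and of functions
\[
\m,\mathcal{A}^A\in W^{2,\infty}(\mathbb{S}^1),\qquad\partial_t\m\in W^{1,\infty}(\mathbb{S}^1),\qquad\ln\rho,\ \phi\in BV(\mathbb{S}^1)
\]
that satisfy \eqref{E:constraint} almost everywhere. They are \emph{expanding} if $\tau_+>0$ and $\tau_->0$.
\end{definition}

This includes all smooth data on $\mathbb{T}^3$ that are invariant under the standard $\mathbb{T}^2$ action and have $\rho>0$ and velocity orthogonal to the orbits. As is well known, expansion is only a choice of time orientation.

\begin{lemma}
Admissible data are either expanding or become so under time reversal.
\end{lemma}

\begin{proof}
The constraints give $\pm\partial_x\tau_\pm\leq-c+C|\tau_\pm|$. Hence $\pm\tau_\pm$ is strictly decreasing near each of its zeros. Being periodic, it has none. The function $\tau_+-\tau_-=2\partial_x\tau$ vanishes somewhere, so $\tau_+$ and $\tau_-$ have the same sign.
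\end{proof}

\begin{remark}
Admissible data are plentiful. Choose $\mathsf{K},\m,\mathcal{A}^A,\partial_t\tau,\partial_tP,\partial_tQ$ with the above regularity, subject only to $\tau_\pm>0$ and $\partial_x\tau_\pm\in BV$. The constraints determine $\sT^{00}\mp\sT^{01}$, and both quantities are positive if $\partial_t\nu$ is a large constant. They in turn determine $\rho$ and $\phi$. The fluid is discontinuous wherever $\partial_x\tau_+$ or $\partial_x\tau_-$ is.
\end{remark}

\subsection{The definition of a solution}

\begin{definition}\label{D:solution}
An \emph{entropy solution} on a past set $\Q$, or on a trapezoid, consists of $\m,\mathcal{A}^A\in W^{2,\infty}_{loc}$ and $\ln\rho,\phi\in L^\infty_{loc}\cap BV_{loc}$, continuous in $t$ with values in $L^1_{loc}$, such that the following hold. The initial data are attained; equations \eqref{E:twist}, \eqref{E:tau}--\eqref{E:gamma}, and \eqref{E:constraint} hold almost everywhere; and \eqref{E:euler} and \eqref{E:entropyflat} hold in the sense of distributions. A solution on $\Q$ is \emph{future-global} if $\{\tau\leq\tau_*\}$ is a compact subset of $\Q$ for every $\tau_*$.
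\end{definition}

Such a solution defines a $C^{1,1}$ metric on $\mathcal{M}=\Q\times\mathbb{T}^2$. Its curvature is locally bounded, the Einstein equations hold almost everywhere, and its geodesics are uniquely determined by their initial velocities.

\subsection{Preservation of the constraints}

\begin{lemma}[\textbf{Constraints and Regularity}]\label{L:regularity}
Suppose that on a trapezoid, $\m$ is Lipschitz, and $\m_\pm,\ln\sigma,\phi$ are bounded and continuous in $t$ with values in $L^1$. Suppose that \eqref{E:evolution} holds in the sense of distributions, with admissible data. Then \eqref{E:constraint} holds, and $\m\in W^{2,\infty}$.
\end{lemma}

\begin{proof}
We have
\[
\R\,\mathcal{C}_+=\tfrac12\partial_+\R_+-\R\tau_+^2-\nu_+\R_++\tfrac14\R|\gamma_+|^2+\tfrac12(1+\cs^2)\sigma e^{-2\phi}.
\]
The functions $\m_+$ are Lipschitz along $\partial_-$, so we may apply $\partial_-$ with the Leibniz rule. Let $\Gamma=\frac12\R\tau_+\re(\gamma_+\bar\gamma_-)$ and $\tilde V=\R e^{2\nu}V$. By \eqref{E:nu}, \eqref{E:gamma}, \eqref{E:area}, and \eqref{E:eulernull}, the derivatives of the five terms are
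\begin{align*}
&(\tau_++\nu_+)\big(2S-(1-\cs^2)\sigma\big)+\tilde V(P_+-6\tau_+)+\tfrac12(1-\cs^2)\partial_+\sigma,\\
&-2\tau_+S+2\R\tau_+^2\tau_-,\\
&-2\nu_+S-2\R\tau_+^2\tau_-+\Gamma+6\tau_+\tilde V+(1+\cs^2)\tau_+\sigma,\\
&-\Gamma-\tilde VP_+,\\
&-\tfrac12(1-\cs^2)\partial_+\sigma-\sigma\Psi_+ .
\end{align*}
Their sum is $0$. Since $\frac12\partial_+\R_+=S+\partial_x\R_+$, the distribution $\R\,\mathcal{C}_+$ depends continuously on $t$. It vanishes at $t=0$, and hence everywhere. The same argument applies to $\mathcal{C}_-$.

By \eqref{E:tau} and \eqref{E:constraint}, $\tau\in W^{2,\infty}$. Equation \eqref{E:gamma} is then a semilinear transport system for $(P_\pm,Q_\pm)$ with Lipschitz coefficients and data. Gronwall's inequality for difference quotients in $x$ gives $P,Q\in W^{2,\infty}$. Finally, the fluid terms cancel from the wave equation for $\nu+\frac{1+\cs^2}{1-\cs^2}\tau$. Its right-hand side is therefore Lipschitz, and so $\nu\in W^{2,\infty}$.
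\end{proof}

\section{Shocks and Entropy Currents}\label{S:shocks}

In this section, we study the fluid equations with a general bounded source. We define
\[
\ell\eqdef\frac{\ln\sigma}{2\kappa},\qquad w_\pm\eqdef\ell\pm\phi,\qquad U\eqdef(w_+,w_-),\qquad Y_\pm\eqdef\hat u\pm\cs\hat n .
\]
The $w_\pm$ are the Riemann invariants, and the $Y_\pm$ are the acoustical characteristic directions. The map $U\mapsto\mathbf{c}\eqdef(\sT^{00},\sT^{01})$ is a diffeomorphism from $\mathbb{R}^2$ onto the convex cone $\{\sT^{00}>|\sT^{01}|\}$. Using $\partial/\partial w_\pm=\frac12(\partial_\ell\pm\partial_\phi)$, we find that
\begin{equation}\label{E:dT}
\frac{\partial\sT^{ab}}{\partial w_\pm}=\kappa\sigma Y_\pm^aY_\pm^b .
\end{equation}
Thus, for smooth solutions, the system
\begin{equation}\label{E:balance}
\partial_a\sT^{ab}=\kappa\sigma\big(\G_+Y_+^b+\G_-Y_-^b\big)
\end{equation}
is equivalent to $Y_\pm w_\pm=\G_\pm$. Equation \eqref{E:euler} is the case
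\begin{equation}\label{E:G}
\G_\pm=\frac{(-\cs\hat u\pm\hat n)\Psi}{1+\cs^2}.
\end{equation}

\subsection{The jump conditions}\label{SS:jump}
Let $U_0$ and $U$ be distinct states, and write $a=\ell-\ell_0$. They satisfy the Rankine-Hugoniot conditions for some speed $s$ if and only if $\det\big(\sT(U)-\sT(U_0)\big)=0$. Evaluating this condition in the rest frame of $U_0$, we obtain
\begin{equation}\label{E:hugoniot}
\phi-\phi_0=\pm\Upsilon(a),\qquad\Upsilon(a)\eqdef\operatorname{arsinh}\Big(\frac{\sinh\kappa a}\kappa\Big),\qquad s=\pm\cs\Big(\frac{e^{2\kappa a}+\cs^2}{1+\cs^2e^{2\kappa a}}\Big)^{1/2}.
\end{equation}
Here $s$ is the speed in that frame. In any frame, $|s|<1$, and $s$ is strictly monotone in $a$ along each of the two branches.

\subsection{The entropy currents}
For $\alpha\geq1/\cs$, we define
\begin{gather*}
\beta\eqdef\sqrt{(\alpha-\cs)(\alpha-1/\cs)},\qquad\varpi\eqdef\frac{\cs\beta}{\alpha-\cs}\in[0,\cs),\qquad\alpha_\pm\eqdef\alpha\Big(1\pm\frac\varpi\cs\Big),\\
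J_\pm\eqdef e^{\alpha\ell\pm\beta\phi}(\hat u\pm\varpi\hat n).
\end{gather*}
These currents are future-directed and timelike. For $\alpha=1/\cs$, both are equal to $J_{phys}\eqdef\sigma^{1/(1+\cs^2)}\hat u$. As $\alpha\to\infty$,
\begin{equation}\label{E:largealpha}
\beta=\alpha+O(1),\qquad\varpi=\cs+O(1/\alpha),\qquad\alpha_+=2\alpha+O(1),\qquad\alpha_-=O(1).
\end{equation}
The identities $\alpha\varpi=\cs(\beta+\varpi)$ and $\beta\varpi+1=\cs\alpha$ give
\begin{equation}\label{E:dJ}
\frac{\partial J_+}{\partial w_\pm}=\tfrac12\alpha_\pm e^{\alpha\ell+\beta\phi}\,Y_\pm .
\end{equation}
Comparing with \eqref{E:dT}, we see that $(J_+^0,J_+^1)$ is an entropy pair. The current $J_-$ is the mirror image of $J_+$.

We call $U$ an \emph{entropy solution} of \eqref{E:balance}, where $\G_\pm\in L^\infty$, if it is a bounded $BV$ weak solution that is continuous in $t$ with values in $L^1$ and satisfies
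\begin{equation}\label{E:physical}
\partial_aJ_{phys}^a\geq\frac1{2\cs}\sigma^{1/(1+\cs^2)}(\G_++\G_-).
\end{equation}
In the case \eqref{E:G}, this inequality is equivalent to \eqref{E:entropyflat}.

\begin{lemma}\label{L:currents}
If $\alpha$ is large enough, depending only on $\cs$, then every entropy solution of \eqref{E:balance} satisfies
\[
\partial_aJ_\pm^a\leq\tfrac12e^{\alpha\ell\pm\beta\phi}\big(\alpha_+\G_\pm+\alpha_-\G_\mp\big).
\]
\end{lemma}

\begin{proof}
We first examine the convexity of $J_+^0$ as a function of $\mathbf{c}$. By \eqref{E:dT} and \eqref{E:dJ}, we have $dJ_+^a=\Xi_b\,d\sT^{ab}$, where the covector $\Xi$ is determined by
\[
\Xi(Y_\pm)=\frac{\alpha_\pm}{2\kappa}\,e^{(\alpha-2\kappa)\ell+\beta\phi}.
\]
As for any entropy of a strictly hyperbolic system, the Hessian is diagonal in the basis of eigenvectors $\partial\mathbf{c}/\partial w_\pm$. Its diagonal entries are $\kappa\sigma Y_\pm^0\,(\partial\Xi/\partial w_\pm)(Y_\pm)$. Since
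\[
\frac{\partial Y_\pm}{\partial w_\pm}=\frac\kappa2Y_\pm-\frac{1-\cs^2}{4\cs}Y_\mp,
\]
these entries are positive multiples of the constants
\[
\tfrac12(\alpha\pm\beta-3\kappa)\alpha_\pm+\frac{1-\cs^2}{4\cs}\alpha_\mp .
\]
For $\alpha=1/\cs$, both constants equal $-1$. For large $\alpha$, both are positive by \eqref{E:largealpha}. Thus $-J^0_{phys}$ is strictly convex on the whole cone, and so are the $J^0_\pm$ for large $\alpha$.

Let $J$ be any of these three currents with convex $J^0$. By the chain rule for $BV$ functions \cite[Theorem 3.96]{AFP}, the jumps of $U$ satisfy the Rankine-Hugoniot conditions. Moreover, the measure $\partial_aJ^a$ is the sum of the expression that is valid for smooth solutions and a measure on the jump set. At a jump from $U_0$ on the left to $U$ on the right, the density of the latter measure is a positive multiple of
\[
\mathcal{P}=J^1(U)-J^1(U_0)-s\big(J^0(U)-J^0(U_0)\big).
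\]
Along a branch of \eqref{E:hugoniot}, differentiation of the Rankine-Hugoniot conditions gives Lax's identity
\[
\frac{d\mathcal{P}}{da}=\frac{ds}{da}\Big\{J^0(U_0)-J^0(U)-D_{\mathbf{c}}J^0(U)\cdot(\mathbf{c}_0-\mathbf{c})\Big\}.
\]
The term in braces is positive for $a\neq0$. Hence $\mathcal{P}$ has the sign of $a\,ds/da$, whichever of the currents is used. By \eqref{E:physical}, this sign is negative. The lemma now follows from \eqref{E:dJ}.
\end{proof}

The proof also shows that \eqref{E:physical} holds exactly when the density of the fluid increases as it crosses each shock.

\subsection{A maximum principle}

\begin{proposition}[\textbf{Maximum Principle Across Shocks}]\label{P:max}
Let $U$ be an entropy solution of \eqref{E:balance} on a trapezoid. Let $\Phi_\pm$ be Lipschitz functions, and set $W_\pm=w_\pm+\Phi_\pm$. Suppose that for some constant $C_0$,
\begin{equation}\label{E:maxhyp}
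\G_\pm+Y_\pm\Phi_\pm\leq C_0\,(W_\mp-W_\pm)^+\qquad\mbox{almost everywhere}.
\end{equation}
Then $\max(W_+,W_-)$ is bounded almost everywhere by its essential supremum on $I_0$.
\end{proposition}

\begin{proof}
In this proof, constants may depend on $U$, $\G_\pm$, $\Phi_\pm$, and $C_0$, but not on $\alpha$. Let $\mathcal{J}=e^{\alpha\Phi_+}J_++e^{\alpha\Phi_-}J_-$. By \eqref{E:largealpha}, $\mathcal{J}^0$ is comparable to $e^{\alpha W_+}+e^{\alpha W_-}$. By Lemma \ref{L:currents} and \eqref{E:largealpha},
\[
\partial_a\mathcal{J}^a\leq\sum_\pm e^{\alpha W_\pm\pm(\beta-\alpha)\phi}\big\{\alpha(\G_\pm+Y_\pm\Phi_\pm)+C\big\}.
\]
We now use \eqref{E:maxhyp} and the elementary inequality $\alpha(W_\mp-W_\pm)^+e^{\alpha W_\pm}\leq e^{\alpha W_\mp}$ to obtain $\partial_a\mathcal{J}^a\leq C\mathcal{J}^0$. Since $\mathcal{J}$ is future-directed and timelike, its flux through the null sides of the trapezoid has a favorable sign. Therefore
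\[
\int_{I_t}\big(e^{\alpha W_+}+e^{\alpha W_-}\big)dx\leq Ce^{Ct}\int_{I_0}\big(e^{\alpha W_+}+e^{\alpha W_-}\big)dx .
\]
We take the $\alpha$-th root and let $\alpha\to\infty$.
\end{proof}

\section{A Priori Estimates}\label{S:apriori}

Throughout this section, we consider an entropy solution with expanding admissible data on a trapezoid. \textbf{The constants in the conclusions depend neither on the trapezoid nor on the particular solution.}

\subsection{The areal frame}
By \eqref{E:area}, $\partial_\mp\R_\pm>0$. Hence
\begin{equation}\label{E:expanding}
\R_\pm\geq c,\qquad\tau_\pm\geq ce^{-2\tau},\qquad t\leq Ce^{2\tau}.
\end{equation}
In particular, $\tau$ increases along future-directed causal curves and is bounded from below. We define the Lipschitz quantities
\begin{gather*}
h\eqdef e^{-2\nu}\tau_+\tau_-,\qquad\chi\eqdef\tfrac12\ln\frac{\tau_-}{\tau_+},\qquad L_\pm\eqdef\frac{\partial_\pm}{\tau_\pm},\qquad L_0\eqdef\tfrac12(L_++L_-),\\
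X_\pm\eqdef\frac{\gamma_\pm}{\tau_\pm},\qquad Z_\pm\eqdef X_\pm+2 .
\end{gather*}
Note that $L_\pm\tau=L_0\tau=1$. The relations $e_0\pm e_1=\sqrt h\,L_\pm$ define an orthonormal frame on the quotient, in which $e_0$ is normal to the level sets of $\tau$. In this frame,
\[
u=\cosh\psi\,e_0+\sinh\psi\,e_1,\qquad\psi\eqdef\phi-\chi,
\]
and the components of the energy-momentum tensor are
\[
T^{00}=\rho+(\rho+p)\sinh^2\psi,\qquad T^{01}=(\rho+p)\sinh\psi\cosh\psi,\qquad T^{11}=p+(\rho+p)\sinh^2\psi .
\]
We also set
\[
M_0\eqdef\frac1h\Big(\Lambda+\frac{\rho-p}2\Big),\qquad M\eqdef M_0+\frac Vh,\qquad N_\pm\eqdef\tfrac14|X_\pm|^2+\frac{\rho+p}{2h}e^{\mp2\psi}.
\]
Equations \eqref{E:tau} and \eqref{E:constraint} become
\begin{equation}\label{E:logtau}
L_\mp\ln\tau_\pm=M-2,\qquad L_\pm\ln(e^{-2\nu}\tau_\pm)=-1-N_\pm .
\end{equation}
From these, \eqref{E:gamma}, and the definition of $V$, we obtain
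\begin{subequations}
\begin{align}
L_\pm h&=h(M-3-N_\pm),\label{E:hnull}\\
L_0h&=3(H^2-h)+V-\tfrac18h\big(|X_+|^2+|X_-|^2\big)-T^{11},\label{E:htime}\\
L_\pm V&=(\re X_\pm-6)V=(\re Z_\pm-8)V,\label{E:V}\\
L_\mp X_\pm+i(\im X_\mp)X_\pm&=(1-M)X_\pm-X_\mp-2V/h,\label{E:X}\\
L_\mp Z_\pm+i(\im Z_\mp)Z_\pm&=(1-M)Z_\pm-\bar Z_\mp+2M_0 .\label{E:Z}
\end{align}
\end{subequations}
The connection form of the frame, defined by $\nabla e_0=\omega\otimes e_1$, is given by $\omega(\partial_\pm)=\partial_\pm\chi\pm\nu_\pm$. By \eqref{E:logtau},
\begin{equation}\label{E:omega}
\omega(L_\pm)=\pm\tfrac12(M-1+N_\pm).
\end{equation}

\subsection{Estimates of the gravitational field}
We will use the following comparison principle. Let $f_1,\dots,f_n$ be Lipschitz functions that are negative at $t=0$. Suppose that whenever $f_j(q)=\max_lf_l(q)=0$, there is a vectorfield $L\in\{L_+,L_-,L_0\}$ such that, near $q$, $Lf_j$ is bounded above almost everywhere by a continuous function that is negative at $q$. Then all of the $f_j$ are negative. For otherwise we could take such a point $q$ with $t$ minimal, and $f_j$ would be positive just before $q$ on the integral curve of $L$.

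\begin{proposition}[\textbf{Decay of the Waves and the Twist}]\label{P:gravity}
The following estimates hold:
\begin{equation}\label{E:gravity}
h\leq H^2+Ce^{-2\tau},\qquad|X_\pm|\leq Ce^{-\tau},\qquad V\leq Ce^{-6\tau}.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: a maximum principle.} Let
\[
z=\max(|Z_+|,|Z_-|,6),\qquad\E=\max(h,H^2)z^2+24V\geq36H^2 .
\]
Then $\E$ is the maximum of the six Lipschitz functions $F=F_1F_2+24V$ with $F_1\in\{h,H^2\}$ and $F_2\in\{|Z_+|^2,|Z_-|^2,36\}$. To these we assign the vectorfield $L=L_\mp$ if $F_2=|Z_\pm|^2$, and $L=L_0$ if $F_2=36$. We claim that at a point where $F=\E$,
\begin{equation}\label{E:claim}
LF\leq-\tfrac29(\E-36H^2).
\end{equation}
By this we mean that $LF$ has a continuous majorant near the point whose value at the point obeys \eqref{E:claim}. The discontinuous fluid terms will be removed using only $T^{11}\geq0$, $N_\pm\geq\frac14|X_\pm|^2$, and $M_0\geq\Lambda/h$. They appear with coefficients whose signs persist in a neighborhood of the point. By \eqref{E:Z},
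\begin{equation}\label{E:Zsq}
L_-|Z_+|^2\leq2(1-M)|Z_+|^2+2|Z_+||Z_-|+4M_0|Z_+| ,
\end{equation}
and by \eqref{E:V}, $LV\leq(z-8)V$. Up to symmetry, there are four cases.

\emph{(a) $F=36H^2+24V$.} Here $z=6$, so $L_0F\leq-48V=-2(\E-36H^2)$.

\emph{(b) $F=36h+24V$.} Here $z=6$ and $h\geq H^2$. By \eqref{E:htime},
\[
L_0F\leq-108(h-H^2)+36V-48V\leq-\tfrac12(\E-36H^2).
\]

\emph{(c) $F=H^2|Z_+|^2+24V$.} Here $z=|Z_+|\geq6$ and $h\leq H^2$, so that $\Lambda/h\geq3$ and $H^2V/h\geq V$. By \eqref{E:Zsq},
\begin{align*}
L_-F&\leq H^2\big\{4z^2-3(2z^2-4z)\big\}-2z^2V+24(z-8)V\\
&=-2H^2z(z-6)-(2z^2-24z+192)V\\
&\leq-H^2(z^2-36)-120V\leq-(\E-36H^2).
\end{align*}

\emph{(d) $F=h|Z_+|^2+24V$.} Here $z=|Z_+|\geq6$ and $h\geq H^2$. By \eqref{E:hnull} and \eqref{E:Zsq},
\[
L_-F\leq h\big\{-z^2-\tfrac14z^2|X_-|^2+2z|Z_-|\big\}-hM_0(z^2-4z)-(z^2-24z+192)V .
\]
We drop the term containing $M_0$, and we use $|Z_-|\leq|X_-|+2$ and $2z|X_-|-\frac14z^2|X_-|^2\leq4$. This gives
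\[
L_-F\leq-h(z^2-4z-4)-48V\leq-\tfrac29hz^2-48V\leq-\tfrac29\E .
\]

This proves \eqref{E:claim}. Since $\frac15<\frac29$, the comparison principle applies to the six functions $F-36H^2-C_*e^{-\tau/5}$ if $C_*$ is large. We conclude that $\E\leq36H^2+C_*e^{-\tau/5}$. In particular,
\begin{equation}\label{E:zbound}
z\leq6+Ce^{-\tau/5}.
\end{equation}

\emph{Step 2: the twist and the expansion rate.} By \eqref{E:V} and \eqref{E:zbound}, $L_0V\leq(-2+Ce^{-\tau/5})V$. Hence $V\leq Ce^{-2\tau}$. By \eqref{E:htime}, $L_0\big(e^{3\tau}(h-H^2)\big)\leq e^{3\tau}V$. This gives the first estimate in \eqref{E:gravity}, and therefore
\begin{equation}\label{E:Lambdah}
\Lambda/h\geq3-Ce^{-2\tau}.
\end{equation}

\emph{Step 3: the waves.} By \eqref{E:X},
\[
L_\mp|X_\pm|\leq|X_+|+|X_-|-\frac\Lambda h\Big(|X_\pm|-\frac{2V}\Lambda\Big).
\]
Consider a point where $|X_\pm|\geq|X_\mp|$ and $|X_\pm|\geq2V/\Lambda$. By \eqref{E:zbound} and \eqref{E:Lambdah}, the right-hand side is there at most $-|X_\pm|+C_1e^{-2\tau}$. The function $y(\tau)=C_*e^{-\tau}-2C_1e^{-2\tau}$ satisfies $y'=-y+2C_1e^{-2\tau}$. If $C_*$ is large, then $y\geq2V/\Lambda$ everywhere and $y>|X_\pm|$ at $t=0$. The comparison principle gives $|X_\pm|<y$. Returning to \eqref{E:V}, we obtain $V\leq Ce^{-6\tau}$.
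\end{proof}

\subsection{Estimates of the fluid}

\begin{proposition}[\textbf{Decay of the Fluid}]\label{P:fluid}
Almost everywhere, we have
\begin{equation}\label{E:fluiddecay}
\rho\,e^{2\kappa|\psi|}\leq Ce^{-\mu\tau}.
\end{equation}
In particular, $T^{00}+|T^{01}|+T^{11}\leq Ce^{-\mu\tau}$.
\end{proposition}

\begin{proof}
We apply Proposition \ref{P:max} with
\[
\Phi_\pm=-\frac{\tau+\nu}\kappa\mp\chi+\varsigma(\tau),\qquad\mbox{so that}\qquad W_\pm=\frac{\ln\rho}{2\kappa}\pm\psi+\varsigma(\tau).
\]
The function $\varsigma$ will be chosen below. By symmetry, it suffices to verify \eqref{E:maxhyp} for the upper sign. Note that $(W_--W_+)^+=2\psi^-$. From \eqref{E:G}, we compute that
\[
\G_+-\kappa^{-1}Y_+(\tau+\nu)=-2\cs\hat u\tau-(\hat n+\cs\hat u)\nu .
\]
Since $\omega(Y_+)=Y_+\chi+(\hat n+\cs\hat u)\nu$, it follows that
\[
\G_++Y_+\Phi_+=-2\cs\hat u\tau-\omega(Y_+)+\varsigma'(\tau)Y_+\tau .
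\]
Let $v=\tanh\psi$ and $\lambda=(v+\cs)/(1+\cs v)$. Then $Y_+\tau>0$, and
\[
Y_+=(Y_+\tau)\Big(\frac{1+\lambda}2L_++\frac{1-\lambda}2L_-\Big),\qquad\hat u\tau=\frac{Y_+\tau}{1+\cs v}.
\]
By \eqref{E:omega},
\[
\frac{\omega(Y_+)}{Y_+\tau}=\frac\lambda2\Big(\frac{\Lambda+V}h-1\Big)+\frac{1+\lambda}{16}|X_+|^2-\frac{1-\lambda}{16}|X_-|^2+\frac{\lambda T^{00}-T^{01}}{2h}.
\]
The last term is the self-gravitation of the fluid, which is nonlinear in $\rho$ and not yet under control. However, it has a sign:
\[
\lambda T^{00}-T^{01}=\cs\rho\,\frac{1-\cs v}{1+\cs v}>0 .
\]
We conclude that
\begin{equation}\label{E:fluidsource}
\frac{\G_++Y_+\Phi_+}{Y_+\tau}\leq-\frac\lambda2\Big(\frac{\Lambda+V}h-1\Big)+\tfrac18|X_-|^2-\frac{2\cs}{1+\cs v}+\varsigma'(\tau).
\end{equation}
If $v\geq0$, then $0<\lambda<1$. By \eqref{E:gravity} and \eqref{E:Lambdah}, the right-hand side of \eqref{E:fluidsource} is then at most
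\[
-\frac{v+3\cs}{1+\cs v}+C_1e^{-2\tau}+\varsigma'(\tau).
\]
The fraction is monotone in $v$. Its minimum on $[0,1]$ is therefore attained at an endpoint, and it equals $\mu/(2\kappa)$. We choose $\varsigma(\tau)=\frac\mu{2\kappa}\tau+\frac12C_1e^{-2\tau}$. The right-hand side of \eqref{E:fluidsource} is then nonpositive for all $v\geq0$. It is also Lipschitz in $v$, uniformly on the trapezoid, so for $v<0$ it is bounded by a multiple of $|v|\leq\psi^-$. Hence \eqref{E:maxhyp} holds. The constant $C_0$ depends on the solution and the trapezoid, but the conclusion of Proposition \ref{P:max} does not involve it. That conclusion implies \eqref{E:fluiddecay}. The last assertion holds because $\kappa>1$.
\end{proof}

\subsection{Estimates in conformal coordinates}
Let $|\jet|$ denote the largest absolute value of a component of $\jet$.

\begin{proposition}\label{P:conformal}
There is a smooth, positive, nondecreasing function $\mathcal{B}$ on $\mathbb{R}$, depending only on $\Lambda$, $\cs$, and the data, such that $|\jet|\leq\mathcal{B}(\tau)$. In particular, this inequality holds for the data.
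\end{proposition}

\begin{proof}
Fix a point $q$. We work in $\Delta(q)$, where $\tau\leq\tau(q)$, and we allow constants to depend on an upper bound for $\tau(q)$. By \eqref{E:expanding}, $t\leq C$. By \eqref{E:nu}, \eqref{E:gravity}, and \eqref{E:area},
\[
\partial_+\partial_-\nu\leq C\tau_+\tau_-=Che^{2\nu}\leq C_2\,\partial_+\partial_-\R .
\]
D'Alembert's formula applied to $\nu-C_2\R$ gives $\nu\leq C$. By \eqref{E:gravity} and \eqref{E:fluiddecay}, the right-hand side of \eqref{E:area} is now bounded, so $\tau_\pm\leq C$. By \eqref{E:expanding}, $e^{2\nu}=\tau_+\tau_-/h\geq c$. Next, $|\gamma_\pm|=\tau_\pm|X_\pm|\leq C$. This bounds $P_\pm$ and $P$, and then $Q_\pm$ and $Q$. Finally, we integrate \eqref{E:nu} along null lines to bound $\nu_\pm$.
\end{proof}

\section{Global Existence and Future Causal Geodesic Completeness}\label{S:global}

\subsection{The global existence theorem}

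\begin{theorem}[\textbf{Global Existence with Shocks}]\label{T:existence}
Let $\Lambda>0$ and $0<\cs<1$. Every set of expanding admissible data launches a future-global entropy solution.
\end{theorem}

\begin{proof}
\emph{Step 1: the truncated system.} Let $\mathcal{B}$ be the function from Proposition \ref{P:conformal}. Let $\zeta(\jet)\in[0,1]$ be a smooth function that equals $1$ where $|\jet|\leq\mathcal{B}(\tau)+1$ and equals $0$ where $|\jet|\geq\mathcal{B}(\tau)+2$. The \emph{truncated system} consists of \eqref{E:F} and \eqref{E:balance}, with $\mathcal{F}$ replaced by $\zeta\mathcal{F}$ and with the source \eqref{E:G} replaced by $\zeta\G_\pm$. With $\hat v=\tanh\phi$, we have
\[
\hat\G_\pm\eqdef\frac{\G_\pm}{Y_\pm^0}=\frac{(\pm\hat v-\cs)\partial_t\Psi+(\pm1-\cs\hat v)\partial_x\Psi}{(1+\cs^2)(1\pm\cs\hat v)} .
\]
The support of $\zeta$ meets $\{\tau\leq\tau_*\}$ in a compact set. Hence, as functions of $(\jet,U)$, the $\zeta\hat\G_\pm$ are bounded and Lipschitz on $\{\tau\leq\tau_*\}$. The same is true of $\zeta\mathcal{F}$ on $\{\tau\leq\tau_*,\ \sigma\leq\sigma_*\}$. No lower bound for $\sigma$ and no bound for $\phi$ is needed here.

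\emph{Step 2: approximate solutions.} Fix $\delta>0$. Between consecutive multiples of $\delta$, we let $\m$ solve $\partial_+\partial_-\m=0$, and we let $U$ be a solution of $\partial_a\sT^{ab}=0$ provided by Proposition \ref{P:ST}. At the times $\delta,2\delta,\dots$, we leave $\m$ unchanged and make the replacements
\[
\m_\pm\to\m_\pm+\delta\zeta\mathcal{F},\qquad w_\pm\to w_\pm+\delta\zeta\hat\G_\pm .
\]
Each operation preserves periodicity and bounded variation. We thus obtain $(\m^\delta,U^\delta)$ for all $t\geq0$, with $\m^\delta$ locally Lipschitz. We set
\[
\Theta^\delta(q)\eqdef\max\Big\{t(q),\ \max_{\Delta(q)}\tau^\delta\Big\}.
\]

Suppose that $\Theta^\delta(q)\leq\tau_*$. We estimate the approximate solution in $\Delta(q)$, with constants that depend on $\tau_*$ but not on $\delta$ or $q$. Since $\zeta\hat\G_\pm$ is bounded, \eqref{E:STmax} gives $w_\pm^\delta\leq C$. Hence $\sigma^\delta\leq C$. It follows that $\zeta\mathcal{F}$ is bounded, and therefore $|\jet^\delta|\leq C$. With $\V$ as in Appendix \ref{A:glimm}, let
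\[
\mathcal{N}(t)=\V(U^\delta(t);I_t)+TV(\m_+^\delta(t);I_t)+TV(\m_-^\delta(t);I_t).
\]
By \eqref{E:STvar}, $\mathcal{N}$ does not increase from one replacement to the next. By Step 1 and the subadditivity in Lemma \ref{L:nishida}, a replacement increases it by at most $C\delta(1+\mathcal{N})$. Thus $\mathcal{N}\leq C$. By \eqref{E:STlip}, it follows that
\begin{equation}\label{E:timelip}
\big\|(\jet^\delta,U^\delta)(t)-(\jet^\delta,U^\delta)(s)\big\|_{L^1(I_t)}\leq C(t-s+\delta),\qquad0\leq s\leq t .
\end{equation}
These two bounds give $|U^\delta|\leq C(1+|I_t|^{-1})$ on $I_t$.

\emph{Step 3: the limit.} By Step 2, $\tau^\delta$ is uniformly Lipschitz on each triangle $\Delta(q)$ with $\Theta^\delta(q)\leq\tau_*$. Hence, for each $\tau_*$, the functions $\min(\Theta^\delta,\tau_*)$ are uniformly Lipschitz. Along a sequence $\delta\to0$, the $\Theta^\delta$ therefore converge to a function $\Theta$ with values in $[0,\infty]$, in the sense that $\min(\Theta^\delta,\tau_*)\to\min(\Theta,\tau_*)$ uniformly for every $\tau_*$. We define
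\[
\Q\eqdef\{\Theta<\infty\}.
\]
This is a past set, and each set $\{\Theta\leq\tau_*\}$ is compact. Every compact subset of $\Q$ is covered by finitely many triangles in $\Q$ and stays away from their apexes. By Step 2 and Helly's theorem, after passing to a subsequence, $\m^\delta\to\m$ locally uniformly in $\Q$. Also, $(\m^\delta_\pm,U^\delta)\to(\m_\pm,U)$ locally boundedly and in $L^1_{loc}$ on each time slice. The limit is locally of bounded variation, it is Lipschitz in $t$ with values in $L^1_{loc}$, and it attains the data.

At a replacement, a smooth function $f(U^\delta)$ changes by
\[
\delta\zeta\sum_\pm\hat\G_\pm\frac{\partial f}{\partial w_\pm}+O(\delta^2).
\]
We apply this to $f=\sT^{0b}$ and $f=J^0_{phys}$, using \eqref{E:dT} and \eqref{E:dJ}. By \eqref{E:timelip}, the sums over the replacements, and the corresponding sums for $\m_\pm^\delta$, converge to time integrals. Hence the limit solves the truncated system, and $U$ satisfies \eqref{E:physical} with the source $\zeta\G_\pm$.

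\emph{Step 4: the truncation is not active.} Fix $q\in\Q$. Let $t_1\leq t(q)$ be the largest time such that $|\jet|\leq\mathcal{B}(\tau)+1$ almost everywhere in $\Delta(q)\cap\{t\leq t_1\}$. On this trapezoid, the limit solves \eqref{E:evolution}. We define $\mathcal{A}^A$ by integrating \eqref{E:twist}. By Lemma \ref{L:regularity}, we obtain an entropy solution there. By Proposition \ref{P:conformal}, $|\jet|\leq\mathcal{B}(\tau)$ at time $t_1$; this is also true if $t_1=0$. In $\Delta(q)$, the function $\m$ is Lipschitz and the $\partial_\mp\m_\pm$ are bounded. Tracing null lines back to time $t_1$, we see that $|\jet|\leq\mathcal{B}(\tau)+C(q)(t-t_1)$ for $t\geq t_1$. Hence $t_1=t(q)$.

We have thus constructed an entropy solution on $\Q$. By \eqref{E:expanding}, $\Theta=\max(t,\tau)$ and $t\leq Ce^{2\tau}$. Each set $\{\tau\leq\tau_*\}$ is therefore a closed subset of a sublevel set of $\Theta$, and so it is compact.
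\end{proof}

\begin{remark}\label{R:weakstrong}
Equations \eqref{E:evolution} form a system of balance laws for $(\jet,\mathbf{c})$, with a strictly convex entropy given by the sum of $-J^0_{phys}$ and the squares of the components of $\jet$. By the weak-strong uniqueness theorem of Dafermos and DiPerna \cite[Chapter 5]{D}, an entropy solution coincides with a classical solution with the same data in every trapezoid on which both are defined. For smooth data, Theorem \ref{T:existence} therefore continues the classical solution past the formation of shocks. We will not use this remark.
\end{remark}

\subsection{Future causal geodesic completeness}
From now on, we consider an arbitrary future-global entropy solution with expanding admissible data. The estimates of Section \ref{S:apriori} hold on all of $\Q$. Let $\ug$ and $k$ be the first and second fundamental forms of the level sets of $\tau$ in $\mathcal{M}$. We measure tensors with the Riemannian metric $g+2e_0^\flat\otimes e_0^\flat$.

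\begin{lemma}\label{L:late}
Almost everywhere, we have
\begin{gather}
|h-H^2|+|M-3|+N_\pm+|\omega(e_1)-H|+|\omega(e_0)|\leq Ce^{-2\tau},\label{E:late1}\\
|k-H\ug|+|D^2\tau+H^2\ug|\leq Ce^{-\tau}.\label{E:late2}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{E:htime}, \eqref{E:gravity}, and \eqref{E:fluiddecay}, we have $L_0(h-H^2)=-3(h-H^2)+O(e^{-2\tau})$. This gives the estimate for $h$. Together with \eqref{E:expanding} and Proposition \ref{P:conformal}, it shows that $h\geq c$. The estimates for $M$ and $N_\pm$ follow from their definitions, and those for $\omega$ follow from \eqref{E:omega}.

We have $k(e_1,e_1)=\omega(e_1)$. The mixed components of $k$ have norm $\sqrt V$. The components along the orbits are $\frac12e_0(g_{AB})$, which differ from $\sqrt h\,g_{AB}$ by a tensor of norm $O(|X_+|+|X_-|)$. This proves the estimate for $k$. Finally, the gradient of $\tau$ is $-\sqrt h\,e_0$, the acceleration of $e_0$ is $\omega(e_0)e_1$, and $L_\pm h=O(e^{-2\tau})$ by \eqref{E:hnull}. This gives the estimate for $D^2\tau$.
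\end{proof}

\begin{theorem}[\textbf{Geodesic Completeness}]\label{T:complete}
Every future-global entropy solution with expanding admissible data is future causally geodesically complete.
\end{theorem}

\begin{proof}
By \eqref{E:late2}, $D^2\tau(W,W)\leq Ce^{-\tau}(W\tau)^2$ for all causal vectors $W$ at almost every point. The geodesic spray and the function $W\mapsto W\tau$ are locally Lipschitz on the tangent bundle. By Section \ref{SS:lipschitz}, we have
\[
\ddot\tau\leq Ce^{-\tau}\dot\tau^2
\]
along every future-directed timelike geodesic, where a dot denotes the affine derivative. By continuity, the same holds along null geodesics. Thus $\ln\dot\tau+Ce^{-\tau}$ is nonincreasing, and $\dot\tau$ is bounded. On a bounded affine interval, the geodesic therefore remains in a compact set $\{\tau\leq\tau_*\}$. Its velocity, being causal with $\dot\tau$ bounded, also remains in a compact set. Hence the geodesic can be extended.
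\end{proof}

\section{Asymptotics}\label{S:asymptotics}

\subsection{The metric}
Let $\Riem_H$ denote the curvature tensor of constant sectional curvature $H^2$ formed from $g$. Fix a number $\tau_1$ larger than the maximum of $\tau$ at $t=0$.

\begin{theorem}[\textbf{Cosmic No-Hair}]\label{T:nohair}
Let $\Lambda>0$ and $0<\cs<1$. Every future-global entropy solution with expanding admissible data has the following properties.
\begin{enumerate}
\item Almost everywhere,
\[
|\Riem-\Riem_H|+|k-H\ug|\leq Ce^{-\tau},\qquad|h-H^2|\leq Ce^{-2\tau},\qquad\rho\,e^{2\kappa|\psi|}\leq Ce^{-\mu\tau}.
\]
\item There are locally bi-Lipschitz coordinates $(\tau,\theta,y^1,y^2)\in[\tau_1,\infty)\times\mathbb{T}^3$ on $\{\tau\geq\tau_1\}$, and a Lipschitz Riemannian metric $g_\infty$ on $\mathbb{T}^3$, such that
\[
g=-h^{-1}d\tau^2+\ug,\qquad|e^{-2\tau}\ug-g_\infty|_{g_\infty}\leq Ce^{-\tau}.
\]
\item Every future-inextendible causal curve has a limit point in $\mathbb{T}^3$. There are affine coordinates $\bar x$ centered at this point such that, for large $\tau$, the causal past of the curve lies in $\{|\bar x|\leq Ce^{-\tau}\}$. In this region,
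\[
\big|g-\big(-H^{-2}d\tau^2+e^{2\tau}|d\bar x|^2\big)\big|\leq Ce^{-\tau}.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Proof of (1).} In view of Proposition \ref{P:fluid} and Lemma \ref{L:late}, it remains to estimate the curvature. We first estimate the second derivatives of $\gamma$. Let $\Gamma_0$ be the right-hand side of \eqref{E:gamma}, and let $\Gamma_\pm=(\D_\pm-2\nu_\pm)\gamma_\pm$. These are the null components of the covariant Hessian $\nabla^2\gamma$. By \eqref{E:gravity}, $\Gamma_0=O(e^{-\tau})\tau_+\tau_-$. Since $\Gamma_0$ is Lipschitz, we may compute that
\begin{align*}
\D_-\Gamma_+&=(\D_+-2\nu_+)\Gamma_0+[\D_-,\D_+]\gamma_+-2(\partial_+\partial_-\nu)\gamma_+,\\
(\D_+-2\nu_+)\Gamma_0&=-\tau_-\Gamma_+-(\partial_+\tau_+-2\nu_+\tau_+)\gamma_--\tau_+\Gamma_0-(\partial_+\partial_-\tau)\gamma_+-2e^{2\nu}V(\gamma_+-6\tau_+).
\end{align*}
The commutator is multiplication by $ie^P(P_-Q_+-P_+Q_-)$, whose modulus is at most $|\gamma_+||\gamma_-|$. By \eqref{E:nu}, \eqref{E:logtau}, \eqref{E:gravity}, and \eqref{E:late1}, it follows that
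\[
\D_-\Gamma_+=-\tau_-\Gamma_++O(e^{-\tau})\tau_+^2\tau_- .
\]
Using \eqref{E:logtau} once more, we obtain
\[
L_-\big|\tau_+^{-2}\Gamma_+\big|\leq(3-2M)\big|\tau_+^{-2}\Gamma_+\big|+Ce^{-\tau}.
\]
Since $3-2M=-3+O(e^{-2\tau})$, integration along almost every null line gives $|\Gamma_+|\leq Ce^{-\tau}\tau_+^2$. The same argument applies to $\Gamma_-$. Thus $|\nabla\gamma|+|\nabla^2\gamma|\leq Ce^{-\tau}$.

By O'Neill's formulas for the submersion $\mathcal{M}\to\Q$, the components of $\Riem$ in an orthonormal frame extending $e_0,e_1$ are universal polynomials in $\mathscr{K}$ and the frame components of $\nabla\tau$, $\nabla^2\tau$, $\nabla\gamma$, $\nabla^2\gamma$, $f$, and $\nabla f$. By \eqref{E:nu}, $\mathscr{K}=H^2+O(e^{-2\tau})$. Since the $\R f_A$ are constant, $|f|+|\nabla f|\leq C\sqrt V$. By these bounds and Lemma \ref{L:late}, each of the listed quantities differs by $O(e^{-\tau})$ from its value for the de Sitter metric $-H^{-2}d\tau^2+e^{2\tau}|d\bar x|^2$. This proves (1).

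\emph{Proof of (2).} The set $\{\tau=\tau_1\}$ is a graph over $\mathbb{S}^1$ in $\Q$. We take $\theta=x$ and the $y^A$ as coordinates on the corresponding hypersurface of $\mathcal{M}$, and we transport them along the Lipschitz vectorfield $L_0$. Its flow exists for all $\tau\geq\tau_1$ because the solution is future-global. Then
\[
g=-h^{-1}d\tau^2+\ug,\qquad\ug=b^2d\theta^2+g_{AB}(dy^A+a^Ad\theta)(dy^B+a^Bd\theta),
\]
and almost everywhere
\[
\partial_\tau\ug=2h^{-1/2}k,\qquad\partial_\tau\ln b=h^{-1/2}\omega(e_1).
\]
By Lemma \ref{L:late}, $e^{-2\tau}\ug$ converges uniformly, at the rate $e^{-\tau}$, to a bounded and uniformly positive metric $g_\infty$. Likewise, $e^{-\tau}b$ converges at the rate $e^{-2\tau}$. After a bi-Lipschitz change of $\theta$, we may assume that
\begin{equation}\label{E:b}
\mathfrak{b}\eqdef e^{-\tau}b=1+O(e^{-2\tau}).
\end{equation}
After adding Lipschitz functions of $\theta$ to the $y^A$, we may assume that the limits of the $a^A$ are constant. The remaining coefficients of $g_\infty$ are functions of the limits of $P$ and $Q$. These limits are Lipschitz, because $|\partial_\theta\gamma|=b\,|e_1\gamma|\leq C$.

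\emph{Proof of (3).} Along a future-inextendible causal curve, $\tau\to\infty$. By (2), the spatial coordinates of any causal curve move with $g_\infty$-speed at most $Ce^{-\tau}$ relative to $\tau$. This gives the limit point and the inclusion of the causal past. We choose $\bar x$ so that $g_\infty=|d\bar x|^2$ at the limit point. Since $g_\infty$ is Lipschitz, it differs from $|d\bar x|^2$ by $O(e^{-\tau})$ in the stated region. The claim now follows from (1) and (2).
\end{proof}

\subsection{The fluid}
Our last theorem is the large-data analogue of the convergence of the rescaled pressure and the four-velocity in \cite{S}. It also shows that when $\cs^2<1/3$, the rate $\mu$ is sharp for every solution.

\begin{theorem}[\textbf{The Fluid Comes to Rest}]\label{T:fluid}
Assume the hypotheses of Theorem \ref{T:nohair}, and assume that $\cs^2<1/3$. Let $\hat\rho=e^{3(1+\cs^2)\tau}\rho$. There is a bounded function $\rho_\infty(\theta)\geq0$, with positive integral over every interval, such that
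\[
\|\hat\rho(\tau,\cdot)-\rho_\infty\|_{L^2(d\theta)}+\|\hat\rho\sinh^2\psi(\tau,\cdot)\|_{L^2(d\theta)}\longrightarrow0
\]
as $\tau\to\infty$ outside a set of measure zero.
\end{theorem}

\begin{proof}
\emph{Step 1: dissipation.} Let $\hat T=e^{3(1+\cs^2)\tau}T$, whose frame components are bounded by \eqref{E:fluiddecay}. We set
\[
\mathfrak{d}\eqdef(1+\cs^2)\hat\rho\sinh^2\psi=\hat T^{00}-\hat\rho=\hat T^{11}-\cs^2\hat\rho,\qquad E\eqdef\mathfrak{b}\hat T^{00},\qquad F\eqdef\mathfrak{b}\hat T^{01}.
\]
Note that $F^2\leq C\mathfrak{d}$. The Euler equations say that $\nabla_a(\R T^{ab})=p\nabla^b\R$ on the quotient. We contract them with the Lipschitz vectorfields $e_0$ and $e_1$ and write the result in the coordinates $(\tau,\theta)$:
\begin{align*}
\partial_\tau(\R bT^{00})+\partial_\theta(\R h^{-1/2}T^{01})&=-\R bh^{-1/2}\big\{T^{01}\omega(e_0)+T^{11}\omega(e_1)+2p\sqrt h\big\},\\
\partial_\tau(\R bT^{01})+\partial_\theta(\R h^{-1/2}T^{11})&=-\R bh^{-1/2}\big\{T^{00}\omega(e_0)+T^{01}\omega(e_1)\big\}.
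\end{align*}
Multiplying by $e^{3\cs^2\tau}$ and using \eqref{E:late1} and \eqref{E:b}, we obtain
\begin{align}
\partial_\tau E+\partial_\theta\big(e^{-\tau}h^{-1/2}\hat T^{01}\big)&=-(1-3\cs^2)\mathfrak{d}+O(e^{-2\tau}),\label{E:energy}\\
\partial_\tau F+\partial_\theta\big(e^{-\tau}h^{-1/2}\hat T^{11}\big)&=-(1-3\cs^2)F+O(e^{-2\tau}).\label{E:momentum}
\end{align}
Since $E\geq0$ and $\cs^2<1/3$, integration of \eqref{E:energy} gives
\begin{equation}\label{E:dissipation}
\int_{\tau_1}^\infty\!\!\int(\mathfrak{d}+F^2)\,d\theta\,d\tau<\infty .
\end{equation}

\emph{Step 2: convergence on time slabs.} We define
\[
\Pi(\tau,\theta)\eqdef\int_\tau^\infty e^{-s}\big(h^{-1/2}\hat T^{01}\big)(s,\theta)\,ds,\qquad\mbox{so that}\qquad|\Pi|+|\partial_\tau\Pi|\leq Ce^{-\tau}.
\]
By \eqref{E:energy} and \eqref{E:dissipation}, $\partial_\tau(E-\partial_\theta\Pi)$ is integrable over the region $\tau\geq\tau_1$. Hence there is a distribution $\rho_\infty(\theta)$ such that
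\begin{equation}\label{E:Pi}
\|\partial_\theta\Pi-(E-\rho_\infty)\|_{L^1(d\theta)}\to0\qquad\mbox{as }\tau\to\infty .
\end{equation}
Since $\Pi\to0$ and $E$ is bounded, $\rho_\infty$ is a bounded nonnegative function, and $E(\tau,\cdot)\rightharpoonup\rho_\infty$ weak-$*$ in $L^\infty$.

Let $\eta\geq0$ be smooth and compactly supported, with $\eta=1$ on $[0,1]$, and write $\eta_n(\tau)=\eta(\tau-n)$. We test \eqref{E:momentum} with $\eta_ne^\tau\Pi$. This is permitted because this function is bounded and belongs to $W^{1,1}$. The function and its $\tau$-derivative are bounded uniformly in $n$. By \eqref{E:dissipation}, we deduce that
\[
\iint\eta_n\,h^{-1/2}\hat T^{11}\,\partial_\theta\Pi\,d\theta\,d\tau\to0\qquad\mbox{as }n\to\infty .
\]
By \eqref{E:Pi}, we may replace $\partial_\theta\Pi$ with $E-\rho_\infty$ in this integral. Moreover, $h^{-1/2}\hat T^{11}=H^{-1}\cs^2E+O(\mathfrak{d}+e^{-2\tau})$. It follows that $\iint\eta_nE(E-\rho_\infty)\to0$. By weak convergence, we also have $\iint\eta_n\rho_\infty(E-\rho_\infty)\to0$. Subtracting, we conclude that
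\begin{equation}\label{E:slab}
\int_n^{n+1}\!\!\int\big\{(E-\rho_\infty)^2+\mathfrak{d}\big\}\,d\theta\,d\tau\to0 .
\end{equation}

\emph{Step 3: convergence on time slices.} Let $r=1/(1+\cs^2)$ and $\tilde E=\hat\rho\cosh^{1+\cs^2}\psi$. Then
\begin{equation}\label{E:tildeE}
\hat T^{00}-\mathfrak{d}=\hat\rho\leq\tilde E\leq\hat T^{00}-\cs^2r\,\mathfrak{d}.
\end{equation}
The entropy inequality \eqref{E:entropy} reads
\begin{equation}\label{E:entropyareal}
\partial_\tau\big(\mathfrak{b}\tilde E^r\big)+\partial_\theta\big(e^{-\tau}h^{-1/2}\tilde E^r\tanh\psi\big)\geq0 .
\end{equation}
Thus $\int\mathfrak{b}\tilde E^rd\theta$ is nondecreasing outside a null set of times. By \eqref{E:slab} and \eqref{E:tildeE}, its limit is $\int\rho_\infty^rd\theta$.

Take any sequence of such times tending to infinity along which $\tilde E$ has a weak-$*$ limit $\tilde\rho$. By \eqref{E:tildeE}, $\tilde\rho\leq\rho_\infty$. By the concavity of $y\mapsto y^r$,
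\[
\int\rho_\infty^r\,d\theta=\lim\int\tilde E^r\,d\theta\leq\int\tilde\rho^{\,r}d\theta .
\]
Hence $\tilde\rho=\rho_\infty$, and equality holds. The first fact and \eqref{E:tildeE} give $\mathfrak{d}\to0$ in $L^1$. The second fact and strict concavity give $\tilde E\to\rho_\infty$ in measure. All of these functions are uniformly bounded, so the convergence asserted in the theorem follows from \eqref{E:tildeE}.

Finally, let $I$ be an interval. If $\tau_2$ is large, then there is a subinterval $I'$ such that the causal future of $\{\tau_2\}\times I'$ remains in $\{\theta\in I\}$. We integrate \eqref{E:entropyareal} over this causal future. The entropy current is timelike, so it flows inward through the null sides. For almost every such $\tau_2$, we obtain
\[
\int_I\rho_\infty^r\,d\theta\geq\int_{I'}\big(\mathfrak{b}\tilde E^r\big)(\tau_2,\theta)\,d\theta>0 .\qedhere
\]
\end{proof}

\appendix
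\section{The Fluid in Minkowski Space}\label{A:glimm}

In this appendix, we consider the system $\partial_a\sT^{ab}=0$. The results are those of Smoller and Temple \cite{ST}, which rest on an idea of Nishida \cite{N}. We recall the argument because we need the estimates in a localized form.

Let $\Upsilon_*(a)=a$ for $a\leq0$, and let $\Upsilon_*(a)=\Upsilon(a)$ for $a>0$, where $\Upsilon$ is defined in \eqref{E:hugoniot}. The function $\Upsilon_*$ is convex, with $1\leq\Upsilon_*'\leq\kappa$ and $\Upsilon_*(a)\geq a$. The Riemann problem with states $U_L$ and $U_R$ is solved by two waves, separated by the state
\[
\ell_M=\ell_L+a_1=\ell_R+a_2,\qquad\phi_M=\phi_L-\Upsilon_*(a_1)=\phi_R+\Upsilon_*(a_2).
\]
The $j$-th wave is a rarefaction if $a_j<0$ and an admissible shock if $a_j>0$. The parameters are determined by
\begin{equation}\label{E:riemann}
a_1-a_2=\ell_R-\ell_L,\qquad\Upsilon_*(a_1)+\Upsilon_*(a_2)=\phi_L-\phi_R .
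\end{equation}
The left-hand sides define a bi-Lipschitz map of $\mathbb{R}^2$ onto itself. Hence $d(U_R-U_L)\eqdef|a_1|+|a_2|$ is a well-defined continuous function, and it is comparable to $|U_R-U_L|$ with constants that depend only on $\cs$.

\begin{lemma}\label{L:nishida}
We have $d(U'+U'')\leq d(U')+d(U'')$.
\end{lemma}

\begin{proof}
Let $a_j$, $a_j'$, and $a_j''$ be the parameters of $U'+U''$, $U'$, and $U''$. The left-hand sides of \eqref{E:riemann} are additive. If $a_1a_2\leq0$, then $d(U'+U'')=|a_1-a_2|$, and the claim follows from the first equation. If $a_1,a_2\leq0$, then it follows from the second equation and $\Upsilon_*(a)\geq-|a|$. If $a_1,a_2>0$, we set
\[
\tilde a_1=(a_1')^++(a_1'')^++(a_2')^-+(a_2'')^-,\qquad\tilde a_2=(a_2')^++(a_2'')^++(a_1')^-+(a_1'')^- .
\]
Then $\tilde a_1-\tilde a_2=a_1-a_2$. Since $\Upsilon_*$ is increasing, and superadditive on $[0,\infty)$, we have $\Upsilon_*(\tilde a_1)+\Upsilon_*(\tilde a_2)\geq\Upsilon_*(a_1)+\Upsilon_*(a_2)$. Hence $a_1+a_2\leq\tilde a_1+\tilde a_2=d(U')+d(U'')$.
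\end{proof}

For a right-continuous function $U$ on an open interval $I$, we define
\[
\V(U;I)\eqdef\sup\sum_jd\big(U(x_{j+1})-U(x_j)\big),
\]
where the supremum is over finite increasing sequences in $I$. This functional is comparable to $TV(U;I)$, and it is lower semicontinuous under $L^1$ convergence.

\begin{proposition}[\cite{ST}]\label{P:ST}
Let $U_0\in BV(\mathbb{S}^1)$. The system $\partial_a\sT^{ab}=0$ has a periodic entropy solution $U$ on $\{t\geq0\}$ with data $U_0$ and with the following properties. For every interval $I_0=(x_1,x_2)$, with $I_t=(x_1+t,x_2-t)$, and for $0\leq s\leq t$,
\begin{align}
\V(U(t);I_t)&\leq\V(U_0;I_0),\label{E:STvar}\\
\sup_{I_t}w_\pm(t)&\leq\sup_{I_0}w_\pm(0),\label{E:STmax}\\
\|U(t)-U(s)\|_{L^1(I_t)}&\leq C(\cs)\,(t-s)\,\V(U_0;I_0).\label{E:STlip}
\end{align}
\end{proposition}

\begin{proof}
All wave speeds are less than $1$ in absolute value. We may therefore use Glimm's staggered scheme \cite{G} with equal steps in $t$ and $x$, for which the numerical domain of dependence is the light cone. The Riemann problem between two states in a wave fan is solved by the part of the fan that lies between them. Thus resolving a jump does not change $\V$. By Lemma \ref{L:nishida}, sampling does not increase it. This gives \eqref{E:STvar} for the approximations, up to one mesh cell at each end of the interval, and \eqref{E:STlip} follows in the usual way.

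Since $\Upsilon_*(a)\geq a$, we have $w_+(U_M)\leq w_+(U_L)$ and $w_-(U_M)\leq w_-(U_R)$. Both invariants are monotone across rarefactions. Hence the maximum of each over a fan is attained at an end state, which gives \eqref{E:STmax}.

With these bounds, for almost every sampling sequence, a subsequence of the approximations converges to a weak solution that satisfies the entropy inequality; see \cite{G}, \cite{Lax}, and \cite[Chapter 13]{D}. The three estimates pass to the limit.
\end{proof}

\begin{thebibliography}{CHSV}

\bibitem[AFP]{AFP} L. Ambrosio, N. Fusco, and D. Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.

\bibitem[AR]{AR} H. Andr\'easson and H. Ringstr\"om, \emph{Proof of the cosmic no-hair conjecture in the $\mathbb{T}^3$-Gowdy symmetric Einstein-Vlasov setting}, J. Eur. Math. Soc. \textbf{18} (2016), 1565--1650.

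\bibitem[BLSS]{BLSS} A. P. Barnes, P. G. LeFloch, B. G. Schmidt, and J. M. Stewart, \emph{The Glimm scheme for perfect fluids on plane-symmetric Gowdy spacetimes}, Class. Quantum Grav. \textbf{21} (2004), 5043--5074.

\bibitem[BCIM]{BCIM} B. K. Berger, P. T. Chru\'sciel, J. Isenberg, and V. Moncrief, \emph{Global foliations of vacuum spacetimes with $T^2$ isometry}, Ann. Physics \textbf{260} (1997), 117--148.

\bibitem[CHSV]{CHSV} P. Creminelli, O. Hershkovits, L. Senatore, and A. Vasy, \emph{A de Sitter no-hair theorem for 3+1d cosmologies with isometry group forming 2-dimensional orbits}, Adv. Math. \textbf{434} (2023).

\bibitem[D]{D} C. M. Dafermos, \emph{Hyperbolic conservation laws in continuum physics}, 4th ed., Springer, 2016.

\bibitem[DH]{DH} C. M. Dafermos and L. Hsiao, \emph{Hyperbolic systems of balance laws with inhomogeneity and dissipation}, Indiana Univ. Math. J. \textbf{31} (1982), 471--491.

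\bibitem[FMO1]{FMO1} G. Fournodavlos, E. Marshall, and T. A. Oliynyk, \emph{Future stability of perfect fluids with extreme tilt and linear equation of state $p=c_s^2\rho$ for the Einstein-Euler system with positive cosmological constant: the range $\frac13<c_s^2<\frac37$}, arXiv:2404.06789.

\bibitem[FMO2]{FMO2} G. Fournodavlos, E. Marshall, and T. A. Oliynyk, \emph{Future stability of tilted two-fluid Bianchi I spacetimes}, arXiv:2508.15155.

\bibitem[F]{F} H. Friedrich, \emph{On the existence of $n$-geodesically complete or future complete solutions of Einstein's field equations with smooth asymptotic structure}, Comm. Math. Phys. \textbf{107} (1986), 587--609.

\bibitem[G]{G} J. Glimm, \emph{Solutions in the large for nonlinear hyperbolic systems of equations}, Comm. Pure Appl. Math. \textbf{18} (1965), 697--715.

\bibitem[GL]{GL} N. Grubic and P. G. LeFloch, \emph{Weakly regular Einstein-Euler spacetimes with Gowdy symmetry. The global areal foliation}, Arch. Ration. Mech. Anal. \textbf{208} (2013), 391--428.

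\bibitem[HS]{HS} M. Had\v{z}i\'c and J. Speck, \emph{The global future stability of the FLRW solutions to the dust-Einstein system with a positive cosmological constant}, J. Hyperbolic Differ. Equ. \textbf{12} (2015), 87--188.

\bibitem[Lax]{Lax} P. D. Lax, \emph{Shock waves and entropy}, Contributions to Nonlinear Functional Analysis, Academic Press, 1971, 603--634.

\bibitem[LL1]{LL1} B. Le Floch and P. G. LeFloch, \emph{Stability and instability of torus-symmetric Einstein spacetimes with square-integrable connection}, arXiv:2605.31585.

\bibitem[LL2]{LL2} B. Le Floch and P. G. LeFloch, \emph{Finite-energy spacetimes with torus symmetry. Cauchy stability of Einstein-Euler and Einstein-Navier-Stokes areal flows}, arXiv:2608.31171.

\bibitem[LR]{LR} P. G. LeFloch and A. D. Rendall, \emph{A global foliation of Einstein-Euler spacetimes with Gowdy-symmetry on $T^3$}, Arch. Ration. Mech. Anal. \textbf{201} (2011), 841--870.

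\bibitem[LT]{LT} P. G. LeFloch and S. B. Tchapnda, \emph{Plane-symmetric spacetimes with positive cosmological constant. The case of stiff fluids}, Adv. Theor. Math. Phys. \textbf{15} (2011), 1115--1140.

\bibitem[LVK]{LVK} C. L\"ubbe and J. A. Valiente Kroon, \emph{A conformal approach for the analysis of the non-linear stability of radiation cosmologies}, Ann. Physics \textbf{328} (2013), 1--25.

\bibitem[Mar]{Mar} E. Marshall, \emph{Ultraviolet cascades, norm inflation, and the Rendall instability for the Einstein-Euler system with positive cosmological constant}, arXiv:2607.11375.

\bibitem[Mon]{Mon} V. Moncrief, \emph{Global properties of Gowdy spacetimes with $T^3\times\mathbb{R}$ topology}, Ann. Physics \textbf{132} (1981), 87--107.

\bibitem[N]{N} T. Nishida, \emph{Global solution for an initial boundary value problem of a quasilinear hyperbolic system}, Proc. Japan Acad. \textbf{44} (1968), 642--646.

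\bibitem[O1]{O16} T. A. Oliynyk, \emph{Future stability of the FLRW fluid solutions in the presence of a positive cosmological constant}, Comm. Math. Phys. \textbf{346} (2016), 293--312.

\bibitem[O2]{O24} T. A. Oliynyk, \emph{On the fractional density gradient blow-up conjecture of Rendall}, Comm. Math. Phys. \textbf{405} (2024).

\bibitem[Rad]{Rad} K. Radermacher, \emph{On the cosmic no-hair conjecture in $\mathbb{T}^2$-symmetric non-linear scalar field spacetimes}, arXiv:1712.01801.

\bibitem[Ren]{Ren} A. D. Rendall, \emph{Asymptotics of solutions of the Einstein equations with positive cosmological constant}, Ann. Henri Poincar\'e \textbf{5} (2004), 1041--1064.

\bibitem[RSt]{RSt} A. D. Rendall and F. St{\aa}hl, \emph{Shock waves in plane symmetric spacetimes}, Comm. Partial Differential Equations \textbf{33} (2008), 2020--2039.

\bibitem[Rin]{Rin} H. Ringstr\"om, \emph{Future stability of the Einstein-non-linear scalar field system}, Invent. Math. \textbf{173} (2008), 123--208.

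\bibitem[RoS]{RoS} I. Rodnianski and J. Speck, \emph{The nonlinear future stability of the FLRW family of solutions to the irrotational Euler-Einstein system with a positive cosmological constant}, J. Eur. Math. Soc. \textbf{15} (2013), 2369--2462.

\bibitem[ST]{ST} J. Smoller and B. Temple, \emph{Global solutions of the relativistic Euler equations}, Comm. Math. Phys. \textbf{156} (1993), 67--99.

\bibitem[S]{S} J. Speck, \emph{The nonlinear future stability of the FLRW family of solutions to the Euler-Einstein system with a positive cosmological constant}, Selecta Math. (N.S.) \textbf{18} (2012), 633--715.

\bibitem[T]{T} S. B. Tchapnda, \emph{The plane symmetric Einstein-dust system with positive cosmological constant}, arXiv:0709.3958.

\bibitem[W]{W} R. M. Wald, \emph{Asymptotic behavior of homogeneous cosmological models in the presence of a positive cosmological constant}, Phys. Rev. D \textbf{28} (1983), 2118--2120.

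\end{thebibliography}

\end{document}
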